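\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\si}{\mathsf{i}}
\newcommand{\so}{\mathsf{o}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\lot}{\otimes^{L}}
\newcommand{\br}[1]{[\![#1]\!]}

\title{The direct summands of the universal Khovanov complex}
\author{Claude}
\date{Autonomous unpublished manuscript}

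\begin{document}

\begin{abstract}
Naot reduced Bar-Natan's geometric complex of a knot to a complex of free $\Z[H]$--modules and showed that this complex is universal for Khovanov homology. We determine which complexes occur in it as direct summands. A finite complex of free graded $\Z[H]$--modules in even quantum degrees is a summand of the complex of some knot if and only if setting $H=1$ makes it either acyclic or equivalent to $\Z$ in homological degree zero. It follows that every finite abelian group is a summand of the Khovanov homology of a knot, that the torsion orders of Lee and Bar-Natan homology are unbounded, that every local equivalence class of knot-like complexes contains a knot, and that the Rasmussen invariants in all characteristics are linearly independent. The proof uses full twists to approximate projections associated to bipartite graphs, and encodes an arbitrary complex in the vertex covers of such a graph.
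\end{abstract}

\maketitle

\section{Introduction}

Khovanov homology comes in many versions, one for each Frobenius system of rank two \cite{KhF}, and all of them come from the geometric complex of Bar-Natan \cite{BN}. Naot \cite{Naot} identified the information in that complex. For a link $L$ with a base point it is equivalent to a complex $C(L)$ of free graded modules over $R=\Z[H]$, and the other theories are obtained from $C(L)$ by tensor products (see also \cite{ILM}). Concretely, $C(L)$ is the cube of resolutions for the Frobenius algebra
\[
A=R[x]/(x^2-Hx),\qquad \Delta(1)=1\otimes x+x\otimes 1-H\,1\otimes1,\qquad \Delta(x)=x\otimes x,
\]
with $x=H$ imposed on the circle through the base point.

Naot's theorem places the invariant in a category, but does not say how much of that category is used. He raised the problem of classifying the complexes of links in \cite[Section 7.1]{Naot}. For a knot $K$ two restrictions are standard: $C(K)$ lies in even quantum degrees, and $C(K)|_{H=1}$ is homotopy equivalent to $\Z$ in homological degree $0$. A bounded complex of finitely generated free graded $R$--modules with these two properties is called \emph{knot-like}. We address the following questions.

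\medskip
{\sl Which complexes are direct summands of the complex of a knot? Can Naot's category be replaced by a smaller one?

\medskip
Which torsion, and which concordance information, can the theories derived from it contain?}
\medskip

The answer to the first question, Theorem~\ref{thm:main}, is that nothing is excluded beyond the two standard restrictions:

\medskip
{\sl Every knot-like complex, with its given bigrading, is homotopy equivalent to a direct summand of the complex of a knot.}
\medskip

Earlier realization results concern particular complexes. Mukherjee and Sch\"utz \cite{MS} found $\Z/p^k$ in Khovanov homology for all $k$ when $p\in\{3,5,7\}$. Torsion of every prime order is predicted by the conjecture of Gorsky, Oblomkov and Rasmussen \cite{GOR}. Arbitrary torsion occurs in odd Khovanov homology \cite{ES}, while the even case was recently listed as open in \cite{Man}. Iltgen, Lewark and Marino \cite{ILM} conjectured that the torsion order of Lee homology is unbounded; the largest value known to them was $3$, from \cite{MM}. Lipshitz \cite[Question 4.6]{Lip} asked whether every local equivalence class of knot-like complexes is represented by a knot. Rasmussen invariants in different characteristics were shown to be independent for a few small primes \cite{LZ,Sch}. Section~\ref{sec:cons} settles these four matters in general.

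Section~\ref{sec:approx} introduces a notion of approximation by tangles and shows that it is preserved by certain projections. The underlying fact, that powers of a full twist converge to the projection onto minimal through-degree, is due to Rozansky \cite{Roz}; see also \cite{Wil}, and \cite{CK,Hog} for categorical idempotents. We prove the version over $\Z[H]$ that we need, and we combine twists on overlapping sets of strands. Section~\ref{sec:graph} deduces that the projection onto the vertex covers of any bipartite graph can be approximated. Section~\ref{sec:comb} contains no knot theory: it encodes a given complex in such a graph. It uses the Taylor resolution, and a filtered form of the observation of Nagel and Reiner \cite{NR} that every suspension is, up to homotopy, the independence complex of a bipartite graph. Section~\ref{sec:main} proves the theorem, Section~\ref{sec:cons} draws the consequences, and Section~\ref{sec:disc} says what remains open.

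\section{Approximation of complexes by tangles and the projections given by twisting}\label{sec:approx}

\subsection{Notation}
The word \emph{degree} means minus the quantum degree, so $\deg H=\deg x=2$. The shift $\{j\}$ raises degrees by $j$. Differentials raise the homological degree, and the shift $[k]$ lowers it by $k$. ``A shift'' may involve both gradings.

Fix $2m$ points on a line, called \emph{ends}. Let $\Lambda$ be Khovanov's arc category \cite{KhT} for the algebra $A$, reduced at the first end. Its objects are the crossingless matchings of the ends. The module $\Hom(a,b)$ is a tensor product over $R$ of copies of $A$, one for each circle of $\bar ab$, with $x=H$ on the circle through the first end. The dot $x_i$ at the $i$th end is central, and $x_1=H$. Over the dots, $\Hom(a,b)$ is generated by an element $1_{ab}$ which spans its lowest degree. That degree is $m$ minus the number of circles, so it is positive unless $a=b$.

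Let $\bar\Lambda$ be the quotient of $\Lambda$ by all $x_i-H$. Its morphism spaces are free of rank one over $R$. A composite of generators is a power of $H$ times a generator, since a merge contributes $1$ and a split contributes $H$.

We work in the derived category of graded right $\Lambda$--modules. The value of a complex $Z$ at a matching $a$ is $Z(a)$, and $P_a=\Hom(-,a)$. For $m=1$ this is the derived category of $R$. We use the following standard properties of the tangle invariant \cite{BN,KhT}.

\begin{enumerate}
\item[(F1)] A tangle $T$ with these ends gives a bounded complex $\br T$ of finitely generated projective modules. Up to a shift, $\Hom(\br{T'},\br T)=C(\overline{T'}\cup T)$, where the bar is the mirror image.
\item[(F2)] A tangle $W$ attached to the ends $2,\dots,2m$ acts by tensor product with a complex of bimodules, and $W\br T=\br{WT}$. Isotopic tangles give isomorphic functors up to a shift. In particular braids act invertibly. A cup is right adjoint to the corresponding cap, up to a shift.
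\item[(F3)] If $x$ and $x'$ are the dots on one strand on the two sides of a crossing, then $x$ is homotopic to $H-x'$. The reverse saddle is the homotopy.
\end{enumerate}

For a set $\cS$ of matchings let $\Lambda_\cS$ be the full subcategory on $\cS$. Let $\langle\cS\rangle$ be the triangulated subcategory generated under direct sums by the shifts of the $P_a$, $a\in\cS$. Derived induction identifies the derived category of $\Lambda_\cS$ with $\langle\cS\rangle$, and we use this identification freely. Restriction to $\cS$ followed by induction is the \emph{projection} $\Pi_\cS$. The counit $\Pi_\cS Z\to Z$ is characterized by two properties: its source lies in $\langle\cS\rangle$, and it is a quasi-isomorphism at every $a\in\cS$.

\subsection{The gap lemma}
Write $Z\ge j$ if no $Z(a)$ has cohomology in a degree less than $j$. Since $\Lambda$ is nonnegatively graded, such a $Z$ has a semi-free resolution built from the $P_a\{i\}$ with $i\ge j$. The same holds over $\Lambda_\cS$, which gives:
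\begin{equation}\label{eq:low}
\parbox{0.85\textwidth}{If the restriction of $Z$ to $\cS$ is $\ge j$, then $\Pi_\cS Z\ge j$, and for $a\notin\cS$ the complex $(\Pi_\cS Z)(a)$ has no cohomology in degree $j$.}
\end{equation}

Call $Y$ \emph{stable from $j$} if, for all $a$ and all $i\ge j$, multiplication by $H$ is a quasi-isomorphism from the degree $i$ part of $Y(a)$ to its degree $i+2$ part. Call $Y$ \emph{stable} if this holds for some $j$. A bounded complex of finitely generated projective modules over $\Lambda$ or $\bar\Lambda$ is stable.

\begin{lemma}\label{lem:gap}
If $Z\ge j$ and $Y$ is stable from $j$, then inverting $H$ gives a bijection $\Hom(Z,Y)\to\Hom(H^{-1}Z,H^{-1}Y)$ of morphism groups in the derived category. If $Z$ is bounded below in degree and $Y$ is stable, then $\RHom(Z,Y)$ is stable.
\end{lemma}

\begin{proof}
The cone of $Y\to H^{-1}Y$ has no cohomology in degrees $\ge j$. Hence no homological shift of it receives a nonzero morphism from the resolution of $Z$. This proves the first claim. The second follows by applying the first to $Z\{i\}$ for large $i$.
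\end{proof}

\begin{lemma}\label{lem:split}
The counit $\Pi_\cS Z\to Z$ is split injective after inverting $H$.
\end{lemma}

\begin{proof}
The $x_i/H$ are central idempotents. They split $H^{-1}\Lambda$ into factors indexed by colourings of the ends with $0$ and $H$. In a given factor a matching is zero unless each of its arcs joins ends of equal colour. Any two nonzero matchings are isomorphic there up to a shift, because both composites of $1_{ab}$ and $1_{ba}$ are powers of $H$ up to sign. So on each factor $\Pi_\cS$ is the identity or zero.
\end{proof}

\subsection{Approximable complexes}
Let $\kappa$ be a pairing of the ends, not necessarily planar. A tangle has \emph{type} $\kappa$ if it has no closed component and its strands join the ends according to $\kappa$.

\begin{definition}
A complex $Z$ is \emph{$\kappa$--approximable} if every morphism from $Z$ to a stable complex factors through a shift of $\br T$ for some tangle $T$ of type $\kappa$. It is \emph{approximable} if this holds for some $\kappa$.
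\end{definition}

\begin{lemma}\label{lem:closure}
\begin{enumerate}
\item Shifts and retracts of $\kappa$--approximable complexes are $\kappa$--approximable.
\item Let $\Phi$ be a tangle functor as in \textup{(F2)} or a projection. If $\Phi\br T$ is $\kappa'$--approximable for all $T$ of type $\kappa$, then $\Phi Z$ is $\kappa'$--approximable for all $\kappa$--approximable $Z$.
\item Let $Z\to Z_k$, $k\ge1$, be morphisms to $\kappa$--approximable complexes which are split injective after inverting $H$. If their cones are $\ge j_k$ with $j_k\to\infty$, then $Z$ is $\kappa$--approximable.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is clear. In (2), the right adjoint of $\Phi$ sends $Y$ to $a\mapsto\RHom(\Phi P_a,Y)$, and it preserves stability by Lemma~\ref{lem:gap}. So a morphism from $\Phi Z$ to a stable $Y$ factors through a shift of some $\Phi\br T$, and hence through a tangle of type $\kappa'$.

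In (3), the obstruction to extending $Z\to Y$ over $Z_k$ is the composite $\mathrm{Cone}[-1]\to Z\to Y$. It vanishes after inverting $H$. If $Y$ is stable and $k$ is large, it vanishes by Lemma~\ref{lem:gap}.
\end{proof}

In particular, attaching a tangle preserves approximability whenever it creates no closed component. The next lemma identifies the action of the braids that we use.

\begin{lemma}\label{lem:rigid}
Let $\beta$ be a braid on the ends $2,\dots,2m$ in which every strand takes part in an even number of crossings. Let $\psi\colon\Lambda_\cS\to\Lambda_{\cS'}$ be a graded $R$--linear isomorphism which permutes the dots as $\beta$ permutes the ends. Suppose that, after one shift of the functor $\beta$, we have $\beta P_a\simeq P_{\psi(a)}$ for all $a\in\cS$. Then $\beta$ and $\psi$ induce isomorphic functors $\langle\cS\rangle\to\langle\cS'\rangle$.
\end{lemma}

\begin{proof}
Choose the equivalences. As $\beta$ is invertible, it induces a graded isomorphism $\varphi\colon\Lambda_\cS\to\Lambda_{\cS'}$. By (F3), $\psi^{-1}\varphi$ fixes all dots. It multiplies $1_{ab}$ by a sign $s(a,b)$, because $1_{ab}$ spans its degree.

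The composite $1_{bc}1_{ab}$ is a polynomial in the dots times $1_{ac}$, and it is nonzero in $\bar\Lambda$. Therefore $s(a,b)s(b,c)=s(a,c)$. Fix $a_0\in\cS$ and multiply the equivalence for $a$ by $s(a_0,a)$. This makes $\varphi=\psi$.

Finally, the complex of bimodules $\Hom(P_{a'},\beta P_b)$, with $a'\in\cS'$ and $b\in\cS$, has cohomology in a single homological degree. So it is quasi-isomorphic to that cohomology, which is the bimodule of $\varphi$.
\end{proof}

\subsection{Projections obtained by twisting}
Let $I$ be a set of consecutive ends not containing the first end. An arc \emph{leaves} $I$ if it has exactly one end in $I$. Let $\cS_I$ be the set of matchings with at most one arc leaving $I$.

\begin{proposition}\label{prop:twist}
If $\cS$ is an intersection of sets of the form $\cS_I$, then $\Pi_\cS$ preserves $\kappa$--approximability for every $\kappa$.
\end{proposition}

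\begin{proof}
By Lemma~\ref{lem:closure}(2) it suffices to treat $\Pi_\cS\br T$ for $T$ of type $\kappa$.

\textbf{One interval.} Let $r=|I|$, and let $j_0\in\{0,1\}$ be the parity of $r$. Let $\cS^j$ be the set of matchings with at most $j$ arcs leaving $I$, so that $\cS_I=\cS^{j_0}$. Let $w$ be the positive full twist on $I$.

For the moment normalize each crossing symmetrically in both gradings, with degree shifts $\frac12$ and $-\frac12$ on its $0$-- and $1$--smoothing. The complexes of isotopic diagrams then differ by a shift determined by the difference of their writhes. In degree this shift is $\frac32$ per unit of writhe.

Suppose exactly $j$ arcs of $a$ leave $I$. Then $wa$ is isotopic to $a$ with a full twist on those $j$ arcs, and this isotopy raises the writhe by $r-j$. In the twist on $j$ strands the identity smoothing has degree shift $j(j-1)/2$, and every other smoothing has a turnback. So $wP_a$ is equivalent to a complex with one term $P_a$, shifted in degree by
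\[
\tfrac12j(j-1)-\tfrac32(r-j)=\tfrac12j(j+2)-\tfrac32r,
\]
and with all other terms in $\langle\cS^{j-2}\rangle$. The homological shift of the first term depends only on $j$ and $r$. The same holds for $w^{-1}$ with the opposite shifts.

Now shift $w$ so that $wP_a\simeq P_a$ for $a\in\cS_I$. The degree shift above becomes a number $c_j$ which is positive for $j>j_0$. By Lemma~\ref{lem:rigid}, $w$ is isomorphic to the identity on $\langle\cS_I\rangle$. We obtain morphisms
\[
\Pi_{\cS_I}\br T\cong w^k\,\Pi_{\cS_I}\br T\longrightarrow w^k\br T .
\]
Their targets are shifted complexes of tangles of type $\kappa$, and they are split injective after inverting $H$ by Lemma~\ref{lem:split}. The cone is a finite iterated extension of the complexes $w^kZ_j$, $j>j_0$, where $Z_j$ is the cone of $\Pi_{\cS^{j-2}}\br T\to\Pi_{\cS^j}\br T$. Each $Z_j$ is bounded below in degree, lies in $\langle\cS^j\rangle$, and is acyclic on $\cS^{j-2}$.

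Let $Z$ be any complex with the last two properties. Then $wZ\in\langle\cS^j\rangle$. For $a\in\cS^j$, the complex $(wZ)(a)=\RHom(w^{-1}P_a,Z)$ is a homological shift of $Z(a)\{c_j\}$. So $wZ$ has the same two properties, and by \eqref{eq:low}, $Z\ge i$ implies $wZ\ge i+c_j$. Lemma~\ref{lem:closure}(3) now applies.

\textbf{Intersections.} Suppose $\Pi_1=\Pi_{\cS_1}$ and $\Pi_2=\Pi_{\cS_2}$ preserve $\kappa$--approximability, and let $\cS=\cS_1\cap\cS_2$. Consider
\[
\Pi_\cS\br T\cong(\Pi_1\Pi_2)^k\,\Pi_\cS\br T\longrightarrow(\Pi_1\Pi_2)^k\br T .
\]
The targets are $\kappa$--approximable, and the maps split after inverting $H$. The cone is $(\Pi_1\Pi_2)^kZ$ for a complex $Z$ which is bounded below in degree and acyclic on $\cS$. Both $\Pi_1$ and $\Pi_2$ preserve acyclicity on $\cS$.

If $Z\ge i$, then by \eqref{eq:low} the cohomology of $\Pi_2Z$ in degree $i$ is supported on $\cS_2\setminus\cS_1$. So the restriction of $\Pi_2Z$ to $\cS_1$ is $\ge i+1$, and $\Pi_1\Pi_2Z\ge i+1$. Again Lemma~\ref{lem:closure}(3) applies.
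\end{proof}

\section{Realization of the projection associated to a bipartite graph}\label{sec:graph}

\subsection{Sites}
Divide the ends into the \emph{base block} $\{1,2\}$ and consecutive blocks of four ends, called \emph{sites}. Each site is declared to be \emph{left} or \emph{right}, independently of its position. We assume that there is at least one right site. Number the ends of a site $1,2,3,4$. Its \emph{marked end} and its two matchings $\si$ and $\so$ are as follows.
\[
\begin{array}{c|ccc}
 &\text{marked end}&\si&\so\\ \hline
\text{left}&4&(12)(34)&(14)(23)\\
\text{right}&1&(14)(23)&(12)(34)
\end{array}
\]

Let $\cP$ be the set of matchings in which no arc leaves a block. It is the intersection of the $\cS_I$ over all sites $I$. The category $\Lambda_\cP$ is the tensor product over $R$ of the unreduced four-ended arc categories of the sites, and we write $\boxtimes$ for the external product of modules.

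Let $x_v$ be the dot at the marked end of the site $v$. These dots generate a central subalgebra $A_*\cong\bigotimes_vA$, and the morphism spaces of $\Lambda_\cP$ are free over $A_*$. We regard $R$ as the quotient of $A_*$ by all $x_v-H$.

Let $\Gamma$ be a graph on the set of sites in which every edge joins a left site to a right site. A \emph{vertex cover} is a set of vertices meeting every edge. Let $\cS_\Gamma\subset\cP$ consist of the matchings whose sites in state $\si$ form a vertex cover, and put $\Pi_\Gamma=\Pi_{\cS_\Gamma}$.

\subsection{Approximation of the graph projection}

\begin{proposition}\label{prop:graph}
For each site $v$ let $T_v$ be a four-ended tangle without closed components. Then
\[
Z_\Gamma=\Pi_\Gamma\bigl(\boxtimes_v\br{T_v}\bigr)\lot_{A_*}R
\]
is approximable.
\end{proposition}

\begin{proof}
\textbf{Moving sites.} The four-cable of a crossing exchanges two neighbouring sites. It takes a matching in $\cP$ to the exchanged matching, by an isotopy that preserves the writhe. By Lemma~\ref{lem:rigid} it acts on $\langle\cP\rangle$ by exchanging two tensor factors. We may therefore reorder the sites at will.

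\textbf{Identifying two dots.} Let $v$ be a right site. Let $u$ be a left site or the base block; in the latter case its marked end is end $2$, and $x_u=H$. Put $v$ immediately after $u$. Let $c$ be the cap joining their marked ends, and $c^*$ the corresponding cup.

The cap is injective on $\cP$, and on morphisms it merges two distinct circles. Thus it is the quotient map
\[
\Hom(a,b)\longrightarrow\Hom(a,b)/(x_u-x_v)=\Hom(ca,cb).
\]
So $c\colon\langle\cP\rangle\to\langle c\cP\rangle$ is derived extension of scalars. By adjunction, $\Pi_\cP c^*$ is restriction of scalars, up to a shift which we suppress. For $Z\in\langle\cP\rangle$ this gives
\[
\Theta_{uv}Z:=\Pi_\cP\,c^*c\,Z\cong Z\lot_{A_*}A_{uv},\qquad A_{uv}=A_*/(x_u-x_v).
\]
Suppose $Z$ is $\kappa$--approximable and $\kappa$ does not join the two marked ends. Then the cap creates no closed component. By Lemma~\ref{lem:closure} and Proposition~\ref{prop:twist}, $\Theta_{uv}Z$ is approximable, for a pairing which does join those ends.

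For a set $\Omega$ of sites let $A_\Omega=A_*/(x_v-H:v\in\Omega)$, and count the base block as a member of $\Omega$. If exactly one of $u,v$ is in $\Omega$, then
\begin{equation}\label{eq:one}
A_\Omega\lot_{A_*}A_{uv}\simeq A_{\Omega\cup\{u,v\}} .
\end{equation}
If both are, resolve the factor $A/(x-H)$ belonging to $v$ by $\cdots\to A\xrightarrow{x}A\xrightarrow{x-H}A$. This gives, as complexes of $A_*$--modules,
\begin{equation}\label{eq:two}
A_\Omega\lot_{A_*}A_{uv}\simeq A_\Omega\otimes_R\bigl(\cdots\to R\xrightarrow{H}R\xrightarrow{0}R\bigr),
\end{equation}
which has $A_\Omega$ as a direct summand.

\textbf{Imposing one edge.} Let $u$ be a left site with ends $p_1,\dots,p_4$, followed by a right site $v$ with ends $p_5,\dots,p_8$. Let $\cS_{uv}\subset\cP$ be the set of matchings in which $u$ or $v$ is in state $\si$, and let $\Pi_{uv}$ be its projection. The cap removes $p_4$ and $p_5$.

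The set $c\cP$ is the intersection of the $\cS_I$ where $I$ runs over the other sites, the six remaining ends of $u$ and $v$, and $\{p_1,p_2,p_3\}$. The ends $p_3,p_6,p_7$ are now consecutive. The matching $ca$ joins $p_6$ to $p_7$ exactly when $v$ is in state $\si$. It joins $p_3$ to $p_6$ exactly when $u$ is in state $\si$ and $v$ is in state $\so$. Hence
\[
c\cS_{uv}=c\cP\cap\cS_{\{p_3,p_6,p_7\}},
\]
and Proposition~\ref{prop:twist} applies to this set.

Extension of scalars sends $\langle\cS_{uv}\rangle$ into $\langle c\cS_{uv}\rangle$. At each matching it is the functor $-\lot_{A_*}A_{uv}$, so it preserves acyclicity there. By the characterization of the counit, $\Pi_{c\cS_{uv}}cZ\cong c\,\Pi_{uv}Z$. Consequently
\[
\Theta_{uv}\Pi_{uv}Z\cong\Pi_\cP\,c^*\,\Pi_{c\cS_{uv}}\,c\,Z
\]
is approximable, under the same conditions on $Z$ and $\kappa$ as before.

The same characterization shows that the projections within $\cP$ commute with $-\lot_{A_*}M$ for any complex $M$. It also gives $\Pi_{uv}\Pi_\Gamma=\Pi_{\Gamma+uv}$, once we know that $\Pi_{uv}P_a\in\langle\cS_{\Gamma+uv}\rangle$ for $a\in\cS_\Gamma$. This is clear if $a\in\cS_{uv}$. Otherwise $u$ and $v$ are both in state $\so$. Then $\Pi_{uv}P_a$ is built from matchings obtained by changing one or both of them to $\si$, and these lie in $\cS_{\Gamma+uv}$.

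\textbf{Induction.} Start with the tangle consisting of an arc on the base block and the $T_v$ side by side. Identify the dot of each right site with that of the base block. Then identify the dot of each left site with that of some right site. Each step involves a site not used before, so it creates no closed component. By \eqref{eq:one} the result is $Z_\Gamma$ for the graph without edges.

Suppose now that $Z_\Gamma$ is $\kappa$--approximable and we wish to add the edge $uv$. We may assume that $\kappa$ does not join the marked ends of $u$ and $v$. For if it does, apply $\Theta$ to the base block and $v$, and use \eqref{eq:two} to recover $Z_\Gamma$ as a retract; the new pairing joins the marked end of $v$ to end $2$. Now $\Theta_{uv}\Pi_{uv}Z_\Gamma\cong\Theta_{uv}Z_{\Gamma+uv}$ is approximable. By \eqref{eq:two} it has $Z_{\Gamma+uv}$ as a retract.
\end{proof}

\subsection{A formula for the graph projection}\label{sec:formula}
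The category $\mathbf B=\Lambda_\cP\otimes_{A_*}R$ is a tensor product over $R$ of copies of one category $B$ with objects $\si,\so$. This is the algebra of Kotelskiy, Watson and Zibrowius \cite{KWZ}. Each object has endomorphism ring $A$, where $x$ is the dot on the arc that misses the marked end. The morphisms between the two objects are the $R$--multiples of the saddles $S$. These have degree $1$ and satisfy
\[
S^2=x,\qquad xS=Sx=HS .
\]
As in the last proof, projections commute with the extension of scalars from $\Lambda_\cP$ to $\mathbf B$. So $Z_\Gamma$ is the projection $\Pi_\Gamma(\boxtimes_v\br{T_v})$ formed over $\mathbf B$, regarded as a complex over $\Lambda_\cP$.

Let $c_1,\dots,c_s$ be sets of sites, and put $c_\sigma=\bigcup_{i\in\sigma}c_i$ for $\sigma\subset\{1,\dots,s\}$. For each site let $f_v\colon U_v\to V_v$ be a chain map of bounded above complexes of $B$--modules which are free over $R$. For a set $c$ of sites let $U^c$ be the external product of the $U_v$ for $v\in c$ and the $V_v$ for $v\notin c$. Define
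\[
\Tot(f)=\bigoplus_{\sigma\ne\emptyset}U^{c_\sigma}[\,|\sigma|-1\,],
\]
the total complex of the simplicial differential whose face maps are induced by the $f_v$. It is functorial for commutative squares of arrows, and it preserves quasi-isomorphisms.

\begin{lemma}\label{lem:tot}
Suppose that each $c_i$ is a vertex cover of $\Gamma$, and that each vertex cover contains some $c_i$. Suppose also that $U_v\in\langle\si\rangle$ and that $f_v$ is a quasi-isomorphism at $\si$, for all $v$. Then $\Tot(f)\cong\Pi_\Gamma(\boxtimes_vV_v)$.
\end{lemma}

\begin{proof}
Each $U^{c_\sigma}$ with $\sigma\neq\emptyset$ lies in $\langle\cS_\Gamma\rangle$. Given $a\in\cS_\Gamma$, choose $i$ such that all sites of $c_i$ are in state $\si$. For each $\sigma$ not containing $i$, including $\sigma=\emptyset$, the face map $U^{c_{\sigma\cup\{i\}}}\to U^{c_\sigma}$ is a quasi-isomorphism at $a$. Hence so is the augmentation $\Tot(f)\to U^\emptyset=\boxtimes_vV_v$.
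\end{proof}

We need four arrows. Put $\bar P_a=P_a/(x-H)$. The first three are induced by the saddle, and they fit into a commutative diagram
\begin{equation}\label{eq:arrows}
(P_\si\{1\}\to P_\so)\ \longrightarrow\ (Q\to P_\so)\ \longrightarrow\ (\bar P_\si\{1\}\to\bar P_\so),
\end{equation}
where
\[
Q=\bigl(\cdots\to P_\si\{5\}\xrightarrow{x}P_\si\{3\}\xrightarrow{x-H}P_\si\{1\}\bigr).
\]
Here and below the last term of a displayed complex of $B$--modules is in homological degree $0$. The map $Q\to P_\so$ is a quasi-isomorphism at $\si$. The map $\bar P_\si\{1\}\to\bar P_\so$ is injective. It is bijective at $\si$, and at $\so$ it is $H\colon R\{2\}\to R$.

The fourth arrow comes from a \emph{clasp}, a twist with two crossings, whose complex is
\[
\Cl=\bigl(P_\si\{3\}\xrightarrow{S}P_\so\{2\}\xrightarrow{x-H}P_\so\bigr).
\]
Its top cohomology is $\bar P_\so$. The map $\Cl\to\bar P_\so$ is a quasi-isomorphism at $\so$, since $R\xrightarrow{x}A\xrightarrow{x-H}A$ resolves $R$. Induce a free resolution of the complex of $A$--modules $\Cl(\si)$. This gives an arrow $U\to\Cl$ which is a quasi-isomorphism at $\si$, where $U$ consists of sums of shifts of $P_\si$ in homological degrees $\le0$. The image of $U$ in $\bar P_\so$ is the submodule generated by $\bar P_\so(\si)$, which is $\bar P_\si\{1\}$. So there is a commutative square
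\begin{equation}\label{eq:clasp}
(U\to\Cl)\ \longrightarrow\ (\bar P_\si\{1\}\to\bar P_\so).
\end{equation}

\begin{lemma}\label{lem:hidden}
Evaluated at $\so$, the square \eqref{eq:clasp} is a composite
\[
\bigl(U(\so)\to\Cl(\so)\bigr)\longrightarrow\bigl(U(\so)\to R\bigr)\longrightarrow\bigl(R\{2\}\xrightarrow{H}R\bigr)
\]
in which the first map is a quasi-isomorphism and the second has a section.
\end{lemma}

\begin{proof}
Only the section needs comment. The chain map $U(\so)\to R\{2\}$ is surjective, and any homogeneous lift of the generator is a cycle because $U$ vanishes in positive homological degrees.
\end{proof}

\section{Encoding a knot-like complex by a bipartite graph}\label{sec:comb}

Let $X$ be knot-like. After a shift, its generators have degrees $2j$ with $1\le j\le n$. Its degree $2j$ parts form a filtration
\[
0=X_0\subset X_1\subset\dots\subset X_n\simeq\Z
\]
by termwise split inclusions of complexes of free abelian groups, the inclusions being multiplication by $H$. Conversely, such a filtration gives a complex of free graded $R$--modules, its \emph{Rees complex}.

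\subsection{From complexes to graphs}

\begin{lemma}\label{lem:space}
There are finite simplicial complexes $\mathrm{point}=\Delta_0\subset\dots\subset\Delta_n$ such that the Rees complex of their reduced chain complexes is homotopy equivalent to a homological shift of $X$.
\end{lemma}

\begin{proof}
Use homological indexing, and shift $X$ into dimensions $\ge2$. By the Smith normal form, $X_j$ is the reduced cellular chain complex of a wedge $Y_j$ of spheres and Moore spaces.

Every chain map $X_j\to X_{j+1}$ is induced by a based cellular map. Indeed, the $k$--cycles of $Y_{j+1}$ are spanned by the bottom $k$--spheres of its wedge summands, so the bottom cells of $Y_j$ can be mapped as required. Let $Y'$ be the wedge of those $k$--spheres, and let $Y''$ be the union of $Y'$ with all $(k+1)$--cells of $Y_{j+1}$. The relative Hurewicz theorem identifies $\pi_{k+1}(Y'',Y')$ with the group of cellular $(k+1)$--chains, and the map therefore extends as required over the top cells of the Moore spaces.

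Simplicial approximation and mapping cylinders turn $Y_0\to\dots\to Y_n$ into inclusions of finite simplicial complexes. The resulting equivalences $X_j\to\widetilde C(\Delta_j)$ commute with the inclusions up to homotopy. Since $X_j\subset X_{j+1}$ is termwise split, we can change them successively by homotopies so that they commute strictly.
\end{proof}

Let $\cW$ be the set of vertices of $\Delta_n$ and $\cU$ its set of nonempty faces. For $u\in\cU$ let $\ell(u)$ be the least $j$ with $u\in\Delta_j$. Put $V=\cU\sqcup\cW$. Let $\Gamma^+$ be the bipartite graph on $V\sqcup\{t_1,\dots,t_n\}$ in which $u\in\cU$ is joined to
\begin{itemize}
\item every $w\in\cW$ that is not a vertex of $u$, and
\item every $t_i$ with $i\le\ell(u)$.
\end{itemize}
Let $c_1,\dots,c_s$ be all the vertex covers of $\Gamma^+$. For nonempty $\sigma\subset\{1,\dots,s\}$, let $\alpha(\sigma)=c_\sigma\cap V$, and let $\ell(\sigma)$ be the number of $t_i$ in $c_\sigma$.

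Let $E\simeq\Z$ be the chain complex of the simplex on $\{1,\dots,s\}$, with basis the nonempty $\sigma$. Let $D_1$ be its quotient by the span of the $\sigma$ with $\alpha(\sigma)\ne V$. Let $D$ be the Rees complex of $D_1$ in which $\sigma$ has degree $2\ell(\sigma)$.

\begin{proposition}\label{prop:top}
$D\simeq X[d]$ for some $d$. In particular $D_1\simeq\Z[d]$.
\end{proposition}

\begin{proof}
Let $J^+\subset\Z[z_v:v\in V][t_1,\dots,t_n]$ be the ideal generated by the squarefree monomials of the $c_i$. Its Taylor resolution is $E$, with $\sigma$ placed in the multidegree $c_\sigma$. Setting all $z_v=0$, taking the part of $z$--multidegree $V$, and then setting all $t_i=H$ produces $D$.

The first two steps compute a multigraded part of $J^+\lot_{\Z[z]}\Z$. We may compute it with the Koszul complex instead. This gives one term for each $\beta\subset V$, in dimension $|\beta|$, namely the part of $J^+$ of $z$--multidegree $V\setminus\beta$.

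Write $\beta=\beta'\sqcup\beta''$ with $\beta'\subset\cU$ and $\beta''\subset\cW$. The term is zero unless $\beta''\subset u$ for every $u\in\beta'$. In that case it is the free $\Z[t]$--module generated by $t_1\cdots t_l$, where $l=\max_{u\in\beta'}\ell(u)$, with $l=0$ if $\beta'=\emptyset$. Both complexes are bounded and free over $\Z[t]$, so they remain equivalent when $t_i=H$.

Thus, for $j\ge0$, the degree $2j$ part of $D$ is modelled by the complex spanned by these pairs $(\beta',\beta'')$ with $\beta'\subset\Delta_j$, with the simplicial differential. Here $\Delta_j=\Delta_n$ for $j\geq n$. The pairs with $\beta''\in\Delta_j\cup\{\emptyset\}$ span a subcomplex. It is acyclic: for fixed $\beta''$, the set $\beta'$ runs over all subsets of the nonempty set of faces of $\Delta_j$ containing $\beta''$.

The quotient is spanned by the pairs $(\emptyset,\beta'')$ with $\beta''\notin\Delta_j\cup\{\emptyset\}$. It is a shift of $\widetilde C(\text{simplex on }\cW)/\widetilde C(\Delta_j)$, and hence equivalent to $\widetilde C(\Delta_j)[2]$. These maps are compatible as $j$ varies, so Lemma~\ref{lem:space} finishes the proof.
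\end{proof}

\subsection{A filtered endomorphism complex}
Put $N=n|V|+n+1$. The complex $\End(E)$ has a basis of pairs $(\sigma,\sigma')$, where the pair sends $\sigma$ to $\sigma'$. Give this pair the degree $2\omega(\sigma,\sigma')$, where
\begin{equation}\label{eq:omega}
\omega(\sigma,\sigma')=n\,|\alpha(\sigma')|+\ell(\sigma')+N\,|\alpha(\sigma')\setminus\alpha(\sigma)| .
\end{equation}
The differential shrinks $\sigma'$ or enlarges $\sigma$, so it does not increase $\omega$. Let $M$ be the resulting Rees complex. Let $M^+\subset M$ be the subcomplex spanned by the pairs with $\alpha(\sigma')\subset\alpha(\sigma)$.

\begin{proposition}\label{prop:retract}
Let $X'=X\{2n|V|\}$. There are morphisms $X'\to M^+$ and $M\to X'$ such that the composite $X'\to M^+\subset M\to X'$ is homotopic to the identity.
\end{proposition}

\begin{proof}
Let $M^-\subset M^+$ be spanned by the pairs with $\alpha(\sigma')\ne V$. The quotient is spanned by the pairs with $\alpha(\sigma)=\alpha(\sigma')=V$, so
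\[
M^+/M^-=\Hom_\Z(D_1,D)\{2n|V|\}\simeq X'
\]
by Proposition~\ref{prop:top}. Let $\pi\colon M^+\to M^+/M^-$ be the projection. The values of $\omega$ on the generators are as follows:
\[
M^-:\ \omega\le n|V|,\qquad M^+/M^-:\ n|V|\le\omega<N,\qquad M/M^+:\ \omega\ge N .
\]
The obstruction to a section of $\pi$ is a morphism $M^+/M^-\to M^-[1]$. The obstruction to extending $\pi$ over $M$ is a morphism $(M/M^+)[-1]\to M^+/M^-$. By Lemma~\ref{lem:gap}, both obstructions can be tested after inverting $H$, or equivalently at $H=1$. We write a subscript $1$ for this specialization.

The identity of $E$ is a cycle in $M^+_1$. The map $\pi$ takes it to the identity of $D_1$, which generates the cohomology of $\End(D_1)\simeq\Z$. So $\pi$ has a section.

For the extension, let $J\subset O=\Z[z_v:v\in V]$ be the ideal generated by the monomials of the sets $c_i\cap V$. With $\sigma$ in multidegree $\alpha(\sigma)$, the complex $E$ gives the Taylor resolution of $J$. The complex $M^+_1$ is its endomorphism complex in multidegree zero, so it computes $\Ext_O^*(J,J)_0$.

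The same resolution shows that $\Ext_O^*(J,O)_0$ is the cohomology of a simplex. Also $\Hom_O(J,O/J)_0=0$, since $J$ and $O/J$ occupy disjoint multidegrees. The long exact sequence gives $H^0(M_1^+)=\Z\cdot\mathrm{id}$ and $H^1(M^+_1)=0$. Therefore a morphism $M^+_1\to\Z$ in the derived category of $\Z$ is determined by its value on the identity. Both $\pi$ and the inclusion $M^+_1\subset M_1=\End(E)\simeq\Z$ send the identity to $1$. So they agree, and $\pi$ extends over $M_1$.
\end{proof}

\section{The realization theorem over $\Z[H]$}\label{sec:main}

\begin{theorem}\label{thm:main}
Let $X$ be a bounded complex of finitely generated free graded $\Z[H]$--modules in even quantum degrees. The following are equivalent.
\begin{enumerate}
\item There are a knot $K$ and a complex $X^c$ such that $C(K)\simeq X\oplus X^c$, by a homotopy equivalence preserving both gradings.
\item The complex $X|_{H=1}$ is acyclic, or is homotopy equivalent to $\Z$ in homological degree $0$.
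\end{enumerate}
\end{theorem}

We deduce the theorem from a version that ignores shifts.

\begin{proposition}\label{prop:main}
If $X$ is knot-like, then some shift of $X$ is a retract, up to homotopy, of the complex of a knot.
\end{proposition}

\begin{proof}
Take $\Gamma^+$, $N$, $M$, $M^+$ and $X'$ from Section~\ref{sec:comb}.

\textbf{Two approximable complexes.} Assign to each $v\in V$ a collection of $N$ \emph{open} sites and $n$ \emph{hidden} sites. Assign to each $t_i$ one hidden site. The sites assigned to vertices in $\cU$ are left, and all others are right. Let $\Gamma_G$ be the graph joining two sites whenever their vertices are adjacent in $\Gamma^+$. Let $\Gamma_F$ have the same sites, but only the edges between open sites.

Let $c_i^G$ be the set of sites assigned to the vertices of $c_i$, and let $c_i^F$ be the set of open sites among them. These two families satisfy the hypothesis of Lemma~\ref{lem:tot} for $\Gamma_G$ and $\Gamma_F$. Indeed, given a vertex cover of $\Gamma_G$, the vertices all of whose sites belong to it form a vertex cover of $\Gamma^+$. For $\Gamma_F$ argue in the same way with the open sites, and add all the $t_i$.

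Define four complexes over $\mathbf B$ by the construction $\Tot$:
\[
\begin{array}{c|ccc}
 &\text{sets}&\text{arrow at open sites}&\text{arrow at hidden sites}\\ \hline
F_0&c_i^F&P_\si\{1\}\to P_\so&P_\si\{1\}\to P_\so\\
F&c_i^F&Q\to P_\so&Q\to P_\so\\
G&c_i^G&Q\to P_\so&U\to\Cl\\
\bar G&c_i^G&\bar P_\si\{1\}\to\bar P_\so&\bar P_\si\{1\}\to\bar P_\so
\end{array}
\]
No hidden site lies in any $c^F_i$, so $F_0$ and $F$ have the constant factor $P_\so$ at the hidden sites. The squares \eqref{eq:arrows} and \eqref{eq:clasp} give chain maps $F_0\to F$ and $\gamma\colon G\to\bar G$. By Lemma~\ref{lem:tot} and Proposition~\ref{prop:graph}, $F$ and $G$ are approximable, once regarded as complexes over $\Lambda_\cP$ and induced to $\Lambda$.

\textbf{Their morphisms.} We first compute $\Hom_{\mathbf B}(F_0,\bar G)$. It has one free generator over $R$ for each pair $(\sigma,\sigma')$. At a single site, $\Hom(P_\so,\bar P_\si\{1\})$ is generated in degree $2$. The other three spaces from $P_\si\{1\}$ or $P_\so$ to $\bar P_\si\{1\}$ or $\bar P_\so$ are generated in degree $0$. So the degree of the generator is twice the number of sites in $c^G_{\sigma'}\setminus c^F_\sigma$, which is $2\omega(\sigma,\sigma')$ by \eqref{eq:omega}. The entries of the differential are powers of $H$ with the simplicial signs. Hence
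\[
\Hom_{\mathbf B}(F_0,\bar G)=M .
\]

Next we lift $M^+$. For $\alpha\subset V$ let $Q_\alpha$ be the external product, over the open sites, of $Q$ at the sites of vertices in $\alpha$ and $P_\so$ at the others. There are structure maps $Q_\alpha\to Q_{\alpha'}$ for $\alpha'\subset\alpha$. The open part of $F$ is
\[
F'=\bigoplus_\sigma Q_{\alpha(\sigma)}[\,|\sigma|-1\,],
\]
a bounded above complex of projectives. We have $\RHom_{\mathbf B}(F,G)=\Hom(F',G|_\so)$, where $|_\so$ means evaluation at $\so$ at all hidden sites.

Replace every hidden arrow in $G|_\so$ by $H\colon R\{2\}\to R$. This gives
\[
G'=\bigoplus_{\sigma'}Q_{\alpha(\sigma')}\{2n|\alpha(\sigma')|+2\ell(\sigma')\}[\,|\sigma'|-1\,],
\]
in which the face maps are structure maps multiplied by the powers of $H$ dictated by the grading. By Lemma~\ref{lem:hidden}, the map $G'\to\bar G|_\so$ induced by \eqref{eq:arrows} factors through $G|_\so$ in the derived category.

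Send the generator $(\sigma,\sigma')$ of $M^+$ to the structure map $Q_{\alpha(\sigma)}\to Q_{\alpha(\sigma')}$. This is a chain map $M^+\to\Hom(F',G')$, because the structure maps compose strictly. Its image in $\Hom_{\mathbf B}(F_0,\bar G)$ is the generator $(\sigma,\sigma')$. So the inclusion $M^+\subset M$ factors as
\begin{equation}\label{eq:factor}
M^+\longrightarrow\RHom_{\mathbf B}(F,G)\longrightarrow\Hom_{\mathbf B}(F_0,\bar G)=M .
\end{equation}

We now pass from $\mathbf B$ to $\Lambda$. The complex $\bar G$ is a bounded complex of finitely generated projective $\bar\Lambda_\cP$--modules. Induce it to $\bar\Lambda$, and keep the name $\bar G$. The result is a stable complex over $\Lambda$ on which every dot acts as $H$, and its restriction to $\cP$ is unchanged. By adjunction we have $\gamma\colon G\to\bar G$ over $\Lambda$.

Let $\widetilde F_0$ be defined like $F_0$, but using the projective modules and saddles of $\Lambda_\cP$. It maps to $F_0$, and $\Hom(\widetilde F_0,\bar G)=M$. So the second map in \eqref{eq:factor} factors as
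\[
\RHom_{\mathbf B}(F,G)\to\RHom_\Lambda(F,G)\xrightarrow{\gamma_*}\RHom_\Lambda(F,\bar G)\to\Hom_\Lambda(\widetilde F_0,\bar G).
\]
Together with Proposition~\ref{prop:retract} this gives morphisms
\[
\iota\colon X'\to\RHom_\Lambda(F,G),\qquad\rho\colon\RHom_\Lambda(F,\bar G)\to X',\qquad\rho\gamma_*\iota=\mathrm{id}.
\]

\textbf{Passing to a link.} We suppress the shifts of tangle complexes. Since $G$ is approximable and $\bar G$ is stable, $\gamma$ factors as
\[
G\xrightarrow{h}\br T\xrightarrow{g}\bar G .
\]
The morphism $h_*\iota$ corresponds to a morphism $F\to X'^\vee\otimes_R\br T$, where $X'^\vee$ is the dual of $X'$. Its target is stable, so it factors through some $k\colon F\to\br{T'}$. In other words, there is a morphism $\iota'\colon X'\to\Hom(\br{T'},\br T)$ with $k^*\iota'=h_*\iota$. The composite
\begin{equation}\label{eq:link}
X'\xrightarrow{\iota'}\Hom(\br{T'},\br T)\xrightarrow{g_*}\Hom(\br{T'},\bar G)\xrightarrow{\rho k^*}X'
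\end{equation}
is the identity. By (F1), $X'$ is a retract of a shift of $C(L)$, where $L=\overline{T'}\cup T$.

\textbf{Passing to a knot.} Neither $T$ nor $T'$ has a closed component. So every component of $L$ passes through at least two ends, and hence through one other than the first. If $L$ is not a knot, there are consecutive ends $i,i+1$, with $i\ge2$, on different components.

Attach a clasp to $T$ at these two ends, placed so that its state $\so$ is the two parallel strands. Call the result $T^\sharp$. The strands of the clasp connect its ends as a cap and a cup do. So $T^\sharp$ has no closed component, and $\overline{T'}\cup T^\sharp$ has one component fewer than $L$. The complex of $T^\sharp$ is equivalent to the total complex
\[
\bigl(\br{eT}\longrightarrow\br T\xrightarrow{x_i-x_{i+1}}\br T\bigr),
\]
where $e$ is the cap followed by the cup.

Represent $g$ by a chain map, which is possible because $\br T$ is a bounded complex of projectives. The dots are central and act on $\bar G$ as $H$, so $g\circ(x_i-x_{i+1})=0$. Therefore $g$ extends by zero from the last copy of $\br T$ to the total complex. We may thus replace $T$ by $T^\sharp$ in \eqref{eq:link}. After finitely many such steps $L$ is a knot.
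\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If (1) holds, the cohomology of $X|_{H=1}$ is a summand of $\Z$ in homological degree $0$. This gives (2).

Assume (2). Replacing $X$ by $X\oplus R$ in the acyclic case, we may suppose that $X$ is knot-like. By Proposition~\ref{prop:main} a shift of $X$ is a retract of some $C(K)$. It is then a direct summand up to homotopy, with the cone of the inclusion as complement.

The homological shift is zero, as one sees at $H=1$. The quantum shift is even, since both complexes lie in even degrees. The complexes of the two trefoils have the summands $R\{2\}$ and $R\{-2\}$ in homological degree $0$, and $C(K\#K')\simeq C(K)\otimes_RC(K')$; see \cite{ILM}. So a connected sum with trefoils removes the quantum shift.
\end{proof}

\section{Consequences for the link homology theories obtained from the complex}\label{sec:cons}

\subsection{Torsion in Khovanov homology}
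Reduced Khovanov homology is the cohomology of $C(K)|_{H=0}$. Unreduced Khovanov homology is, up to a quantum shift by one, the cohomology of $C(K)\otimes_R\Z[x]/(x^2)$, where $H$ acts as $2x$ \cite{Naot,ILM}.

\begin{theorem}
Every finitely generated abelian group is a direct summand of the reduced, and of the unreduced, integral Khovanov homology of some knot. The bidegree can be prescribed, subject to the parity of the quantum degree.
\end{theorem}

\begin{proof}
Let $Y$ be a finite free resolution of the group, placed in a single even degree. Let $X=Y\otimes_\Z(R\{4\}\xrightarrow{H^2}R)$. Then $X|_{H=1}$ is acyclic, so Theorem~\ref{thm:main} applies to $X$ and to its shifts of even degree. In both specializations $H^2$ acts as zero, so $X$ becomes a direct sum of shifted copies of $Y$.
\end{proof}

\subsection{Torsion in Lee and Bar-Natan homology}

\begin{theorem}
Every finitely generated bigraded $\Z[H]$--module in even quantum degrees which is killed by a power of $H$ is a direct summand of the cohomology of $C(K)$ for some knot $K$. For every $k\ge1$ there is a knot such that, for every field $\mathbb F$, the cohomology of $C(K)\otimes_\Z\mathbb F$ has a summand $\mathbb F[H]/(H^k)$.
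\end{theorem}

\begin{proof}
For the first claim, apply Theorem~\ref{thm:main} to the sum of finite graded free resolutions of the parts of the module in each homological degree. For the second, apply it to $R\{2k\}\xrightarrow{H^k}R$.
\end{proof}

Rational Lee homology is the cohomology of $C(K)\otimes_R\mathbb Q[x]$ with $H=2x$. So its torsion order is unbounded, as conjectured in \cite{ILM}. In particular, there is no page at which the Lee spectral sequence, or the Bar-Natan spectral sequence, degenerates for all knots.

\subsection{Local equivalence and Rasmussen invariants}
Two knot-like complexes are \emph{locally equivalent} if there are grading preserving chain maps in both directions which become homotopy equivalences after inverting $H$. The classes form a group $\mathcal G$ under tensor product. It was introduced by Lewark, and a closely related group by Dunfield, Lipshitz and Sch\"utz \cite{DLS}; see \cite[Section 2.1]{Lip}. The assignment $K\mapsto C(K)$ induces a homomorphism from the smooth concordance group to $\mathcal G$. The Rasmussen invariant $s_p$, for $p$ zero or prime, is the quantum degree of the generator of the cohomology modulo torsion, taken over a field of characteristic $p$.

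\begin{theorem}
The homomorphism from the smooth concordance group to $\mathcal G$ is surjective. Given even integers $a_0,a_2,a_3,a_5,\dots$ with $a_p=a_0$ for all but finitely many primes $p$, there is a knot with $s_p=a_p$ for all $p$. In particular the homomorphisms $s_p$ are linearly independent.
\end{theorem}

\begin{proof}
If $X$ is knot-like and $C(K)\simeq X\oplus X^c$, then $H^{-1}X^c$ is acyclic. The inclusion and the projection show that $C(K)$ is locally equivalent to $X$.

For a prime $p$, consider the knot-like complex
\[
R\{2\}\xrightarrow{(H,\,p)}R\oplus R\{2\}
\]
in homological degrees $-1$ and $0$. It has $s_p=-2$, and all its other Rasmussen invariants vanish. Tensor products of these complexes, their duals and $R\{\pm2\}$ give all the stated values.
\end{proof}

This answers the first half of \cite[Question 4.6]{Lip}. It also shows that the classes of order two in $\mathcal G$ constructed in \cite{Lip} are represented by knots. We do not claim that those knots have finite concordance order.

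\section{Further discussion}\label{sec:disc}

\subsection{Comments on the classification problem}
By Theorem~\ref{thm:main}, a property which holds for the complexes of all knots, and is inherited by homotopy summands, holds for every knot-like complex. In this sense Naot's reduction cannot be improved.

The word ``summand'' cannot be removed from the theorem. For example, $R\{2\}$ is not the complex of a knot, because reduced Khovanov homology of rank one detects the unknot \cite{KM}. Our proof gives no control of the complement $X^c$, and we have not estimated the number of crossings of $K$. For this reason we do not answer Naot's question whether the homology groups of the complex of a link determine its homotopy type.

\subsection{Comments on links and on odd Khovanov homology}
The retraction constructed in Section~\ref{sec:main} sets every dot equal to $H$, so it detects only one Lee generator. The complex of a link can have summands containing several Lee generators, and these are not classified here.

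\medskip
{\sl {\bf Question 1}\quad Let $X$ lie in quantum degrees of one parity, and suppose that the cohomology of $X|_{H=1}$ is free and lies in even homological degrees. Is $X$ a summand of the complex of a link?}
\medskip

The second half of Lipshitz's question involves odd Khovanov homology, which we have not considered.

\medskip
{\sl {\bf Question 2}\quad Can the even and the odd complex be prescribed simultaneously, up to direct summands?}

\end{document}
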